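\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}

\title[Controllability of compressible Navier--Stokes equations]{Local exact controllability of the compressible Navier--Stokes equations under the flushing condition alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the barotropic compressible Navier--Stokes equations on the torus, in any dimension, controlled by a localized force acting in the momentum equation only. We prove local exact controllability to every trajectory which is analytic in space, under the sole geometric assumption that each fluid particle of this trajectory passes through the control region. This assumption is necessary up to taking the closure of the region. The final positions of all the particles can be prescribed as well. In particular, a force supported in an arbitrarily small ball controls the fluid near a uniform flow with rationally independent velocity components. The main step is the null-controllability of linear Kelvin--Voigt systems with time-dependent coefficients from any moving support that sweeps the torus. These systems are not smoothing, but a two-point problem in time isolates a family of solutions which are. We treat this family by a Lebeau--Robbiano method that requires no commutation with frequency cutoffs.
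\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Controllability of viscous compressible fluids}

This work deals with the system
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\[2pt]
\rho(\partial_tu+u\cdot\nabla u)-\mu\Delta u-(\lambda+\mu)\nabla\dv u+\nabla p(\rho)=\rho b+f,
\end{array}\right.
\end{equation}
posed on $(0,T)\times\T^d$, where $\T^d=\R^d/2\pi\Z^d$ and $d\geq1$. The viscosities satisfy $\mu>0$ and $\nu=\lambda+2\mu>0$. The pressure law $p\in C^\infty(0,+\infty)$ and the smooth body force $b$ are given. The control is the force $f$, which must be supported in an open set $\cO\subset(0,T)\times\T^d$, for instance $\cO=(0,T)\times\omega$. No control acts in the continuity equation, so that mass is conserved.

We write $H^r=H^r(\T^d)$, with norm $\|\cdot\|_r$, and $L^2H^r$ for $L^2(I;H^r)$ when the time interval $I$ is clear. When dealing with \eqref{NS}, we fix an integer $s>d/2$ and consider solutions such that
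$$\rho\in C([0,T];H^s),\quad \rho>0,\quad u\in C([0,T];H^s)\cap L^2H^{s+1},\quad f\in L^2H^{s-1}.$$
A \emph{trajectory} is a smooth solution $(\bar\rho,\bar u)$ on $[0,T]\times\T^d$ with $f=0$. We set $\bar\rho_0=\bar\rho(0)$ and $\bar u_0=\bar u(0)$.

\begin{definition}[Local exact controllability]\label{def}
System \eqref{NS} is \emph{locally exactly controllable to $(\bar\rho,\bar u)$ from $\cO$} if there are $\eps,C>0$ with the following property. Whenever
$$e_0=\|(\rho_0-\bar\rho_0,u_0-\bar u_0)\|_s\leq\eps,\qquad \int_{\T^d}\rho_0=\int_{\T^d}\bar\rho_0,$$
there are a control $f$, compactly supported in $\cO$, and a solution starting from $(\rho_0,u_0)$ such that $(\rho,u)(T)=(\bar\rho,\bar u)(T)$ and
\begin{equation}\label{cost}
\|f\|_{L^2H^{s-1}}+\sup_{[0,T]}\|(\rho-\bar\rho,u-\bar u)\|_s+\|u-\bar u\|_{L^2H^{s+1}}\leq Ce_0.
\end{equation}
\end{definition}

Let $\bar X$ be the flow of $\bar u$, defined by $\partial_t\bar X=\bar u(t,\bar X)$ and $\bar X(0,y)=y$. Since the density is transported, the natural geometric requirement is the \emph{flushing condition}
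\begin{equation}\label{flush}
\forall y\in\T^d,\ \exists t\in(0,T),\qquad (t,\bar X(t,y))\in\cO .
\end{equation}

The one-dimensional case is well understood. Local exact boundary controllability to constant states with non-zero velocity is due to Ervedoza, Glass, Guerrero and Puel \cite{EGGP}, and non-constant trajectories are reached in \cite{ES}. On the circle, a force in the momentum equation suffices near such constant states \cite{CMRR,MRR}. Beauchard, Koenig and Le Balc'h \cite{BKL} determined the minimal control time for general parabolic-transport systems with constant coefficients on the circle.

In dimensions two and three, the closest earlier result is that of Ervedoza, Glass and Guerrero \cite{EGG}, extended to heat-conducting fluids by Molina \cite{Mol}. It gives local exact controllability in $H^2\times H^2$ to a \emph{constant} state, with a control acting on the \emph{whole} boundary of a domain. On the torus, this corresponds to controls in \emph{both} equations, supported in the complement of the domain.

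The proof in \cite{EGG} uses Carleman weights carried by the flow, and such weights put strong constraints on the control region. This is explicit in the work of Chaves-Silva, Rosier and Zuazua \cite{CRZ} on the equation of viscoelasticity
\begin{equation}\label{visco}
\partial_t^2\xi-\Delta\partial_t\xi-\Delta\xi=h,
\end{equation}
which is a scalar model for the linearization of \eqref{NS}. There, the moving support of $h$ has to sweep the domain, and also to disconnect it while doing so. A small moving ball is thus excluded when $d\geq2$. A sweeping condition alone is known to govern the observability of the linear heat equation with an analytic memory kernel depending only on time \cite{WZZ}. For \eqref{NS} with $d\geq2$, whether \eqref{flush} is sufficient has remained open as far as we know, even for constant trajectories.

We prove that it is sufficient for all trajectories which are analytic in space. Our starting point is an idea of Beauchard and Pravda-Starov \cite{BPS}. They observed that the Lebeau--Robbiano method \cite{LR} needs neither eigenfunctions nor commutation between the evolution and the frequency cutoffs, as long as a quantitative smoothing estimate is available. The linearization of \eqref{NS} has no such smoothing property. However, the solutions of the adjoint system whose non-parabolic component vanishes at a prescribed \emph{later} time do have one. They solve a parabolic equation with a non-local term that only involves the future, where the solution is smoother than at present. This replaces the spectral splitting into parabolic and hyperbolic branches used in \cite{LZ,BKL}, which is not available for time-dependent coefficients.

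\subsection{Some facts about systems of Kelvin--Voigt type}\label{facts}

A function on $[0,T]\times\T^d$ is called \emph{analytic in space} if, for some $\delta_0>0$, it extends to a smooth function on $[0,T]\times\{|\operatorname{Im}y|\leq\delta_0\}$ which is holomorphic in $y$.

Let $\mathcal A(t)$ and $\mathcal B(t)$ be differential operators of order at most two on $\T^d$, whose coefficients are real $m\times m$ matrices and are analytic in space. We assume that the principal part $\sum a_{jk}\partial_j\partial_k$ of $\mathcal A$ satisfies, for some $c>0$,
\begin{equation}\label{LH}
\forall n\in\R^d,\ \forall v\in\R^m,\qquad \sum_{j,k}n_jn_k\,a_{jk}(t,y)v\cdot v\geq c|n|^2|v|^2 .
\end{equation}
The associated \emph{Kelvin--Voigt system} is
\begin{equation}\label{KV}
\partial_t^2\xi=\mathcal A(t)\partial_t\xi+\mathcal B(t)\xi+g,\qquad (\xi,\partial_t\xi)(0)=(\xi_0,\xi_1).
\end{equation}
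Its adjoint, after time reversal, is the case $F=G=0$ of the system
\begin{equation}\label{adj}
\partial_t\phi=A(t)\phi+\zeta+F,\qquad \partial_t\zeta=B(t)\phi+G,
\end{equation}
where $A$ and $B$ satisfy the same assumptions as $\mathcal A$ and $\mathcal B$. We write $U=(\phi,\zeta)$ and $\cH^r=H^r\times H^{r-1}$. Unless $F$ and $G$ are mentioned, they are zero.

For each $r\in\R$, G{\aa}rding's inequality gives
\begin{equation}\label{gard}
\operatorname{Re}(A(t)\phi,\phi)_r\leq-c\|\phi\|_{r+1}^2+C\|\phi\|_r^2 ,
\end{equation}
where $(\cdot,\cdot)_r$ is the scalar product of $H^r$. For solutions of \eqref{adj}, it follows that
\begin{align*}
\tfrac{d}{dt}\|\phi\|_r^2+c\|\phi\|_{r+1}^2&\leq C\big(\|\phi\|_r^2+\|\zeta\|_{r-1}^2+\|F\|_{r-1}^2\big),\\
\tfrac{d}{dt}\|\zeta\|_{r-1}^2&\leq C\|\zeta\|_{r-1}\big(\|\phi\|_{r+1}+\|G\|_{r-1}\big).
\end{align*}
By Galerkin's method and Gronwall's lemma, \eqref{adj} is therefore well posed on $[t_0,T]$, and
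\begin{equation}\label{energy}
\sup_{[t_0,T]}\|U\|_{\cH^r}+\|\phi\|_{L^2H^{r+1}}\leq C\big(\|U(t_0)\|_{\cH^r}+\|(F,G)\|_{L^2H^{r-1}}\big).
\end{equation}
Similarly, for any $s\in\R$, system \eqref{KV} is well posed and
\begin{equation}\label{energy2}
\|\xi\|_{E([0,T])}\leq C\big(\|\xi_0\|_{s+1}+\|\xi_1\|_s+\|g\|_{L^2H^{s-1}}\big),
\end{equation}
where
$$\|\xi\|_{E(I)}=\sup_I\big(\|\xi\|_{s+1}+\|\partial_t\xi\|_s\big)+\|\partial_t\xi\|_{L^2(I;H^{s+1})}.$$

\subsection{Statements of the main results}

\subsubsection{Local exact controllability of the compressible Navier--Stokes equations}

\begin{theorem}\label{main}
Let $(\bar\rho,\bar u)$ be a trajectory such that $\bar\rho$, $\bar u$ and $b$ are analytic in space. Assume that $p$ is real-analytic or that $\bar\rho$ is constant. If the open set $\cO$ satisfies \eqref{flush}, then \eqref{NS} is locally exactly controllable to $(\bar\rho,\bar u)$ from $\cO$.

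Moreover, let $\Phi=\bar X(T)\circ(\id+\beta)$, with $\|\beta\|_{s+1}\leq\eps$, be any map sending the measure $\rho_0\,dx$ to $\bar\rho(T)\,dx$. Then the control can be chosen so that, in addition, the flow of $u$ at time $T$ equals $\Phi$. In this case, \eqref{cost} holds with $e_0+\|\beta\|_{s+1}$ in place of $e_0$.
\end{theorem}

When $d=2,3$, one may take $s=2$, which is the regularity of \cite{EGG}. The next statement shows that \eqref{flush} is sharp. It expresses the persistence of density singularities, a phenomenon known from the work of Hoff \cite{Hoff}.

\begin{proposition}\label{nec}
Assume that the curve $\{(t,\bar X(t,y_0)):0\leq t\leq T\}$ does not meet $\overline{\cO}$. There are $\eps>0$ and a ball $V$ centered at $y_0$ such that every solution of \eqref{NS} with
$$\operatorname{supp}f\subset\overline{\cO},\qquad\|u-\bar u\|_{L^1(0,T;L^\infty)}\leq\eps,\qquad\rho(T)=\bar\rho(T),$$
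satisfies $\rho(0)\in H^{s+1}(V)$. In particular, \eqref{NS} is not locally exactly controllable to $(\bar\rho,\bar u)$ from $\cO$.
\end{proposition}

Our results do not cover domains with walls, trajectories which are merely smooth, or the borderline case where \eqref{flush} fails although every particle touches $\overline{\cO}$.

\subsubsection{Null-controllability and observability of Kelvin--Voigt systems}

\begin{theorem}\label{lin}
Let $s\in\R$ and let $Q$ be an open subset of $(0,T)\times\T^d$ whose projection on $\T^d$ is onto. For every $(\xi_0,\xi_1)\in H^{s+1}\times H^s$, there is $g\in L^2H^{s-1}$, compactly supported in $Q$, such that the solution of \eqref{KV} satisfies $\xi(T)=\partial_t\xi(T)=0$.
\end{theorem}

In the periodic setting, this removes the topological assumptions of \cite{CRZ} for equation \eqref{visco}. We derive Theorem \ref{lin} from a quantitative observability estimate. Call $\chi\in C^\infty([0,T]\times\T^d;\R)$ a \emph{sweeping cutoff} if it equals $1$ in a neighborhood of a set
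\begin{equation}\label{boxes}
\big([0,\tau_*]\times\overline{V_0}\big)\cup\bigcup_{i=1}^{k}\big(\overline{I_i}\times\overline{V_i}\big),
\end{equation}
where $\tau_*>0$, the $I_i$ are open intervals with $\overline{I_i}\subset(\tau_*,T)$, the $V_i$ are open balls, and $V_1\cup\dots\cup V_k=\T^d$.

\begin{theorem}\label{obs}
Let $r\in\R$ and let $\chi$ be a sweeping cutoff. There are $\tau,C>0$ such that, for all $0\leq t_0<t_1\leq\tau/2$, every solution of \eqref{adj} on $[t_0,T]$ with $U(t_0)\in\cH^r$ satisfies
$$\|U(t_1)\|_{\cH^r}\leq\exp\Big(\frac{C}{t_1-t_0}\Big)\|\chi\phi\|_{L^2(t_0,T;H^{r+1})}.$$
\end{theorem}

The observation lasts for the whole sweeping time, yet the constant is that of a heat equation observed during the time $t_1-t_0$. This is what allows us to absorb the nonlinear terms.

\subsubsection{Outline of the work}
Section \ref{secLR} states the version of the Lebeau--Robbiano method that we need, whose proof is postponed to the appendix. Theorems \ref{obs} and \ref{lin} are proved in Section \ref{seclin}, Theorem \ref{main} in Section \ref{secNS}, and Proposition \ref{nec} in Section \ref{secnec}. Section \ref{secapp} applies these results to uniform flows.

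\section{Lebeau--Robbiano method under analytic smoothing}\label{secLR}

We denote by $\ell(D)$ the Fourier multiplier with symbol $\ell(n)$, $n\in\Z^d$, and by $\pi_N$ the orthogonal projection onto the frequencies $|n|\leq N$.

\begin{theorem}\label{LRthm}
Let $r\in\R$, $\delta>0$, $C_0\geq1$, and let $\kappa\in C^\infty(\T^d)$ be equal to $1$ on some ball. There is $C>0$ with the following property. If $0<t_1-t_0\leq1$ and if $\phi\in C([t_0,t_1];H^r)$ satisfies, for all $t_0\leq t<t'\leq t_1$,
\begin{equation}\label{dissip}
\|\phi(t')\|_r\leq C_0\|\phi(t)\|_r,\qquad \|e^{\delta|D|}\phi(t')\|_r\leq C_0e^{\frac{\delta}{t'-t}}\|\phi(t)\|_r,
\end{equation}
then
$$\|\phi(t_1)\|_r\leq\exp\Big(\frac{C}{t_1-t_0}\Big)\|\kappa\phi\|_{L^2(t_0,t_1;H^r)}.$$
\end{theorem}

Assumption \eqref{dissip} contains the dissipation estimate
$$\|(1-\pi_N)\phi(t')\|_r\leq C_0e^{-\delta(N-\frac1{t'-t})}\|\phi(t)\|_r .$$
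As in \cite[Theorem 2.1]{BPS}, nothing else is required from the evolution. The dissipation rate is here only linear in $N$, like the exponent in the spectral inequality for $\pi_N$. This is the endpoint excluded in \cite{BPS}. It is reached by using the spectral inequality in its interpolation form, as Escauriaza, Montaner and Zhang do in \cite{EMZ}. Theorem \ref{LRthm} is thus a variant of known results, and the issue is to find solutions to which it applies.

\section{Proof of observability and null-controllability of Kelvin--Voigt systems}\label{seclin}

We fix $r\in\R$ and a sweeping cutoff $\chi$. The time $\tau\in(0,\min(1,\tau_*))$ is chosen small enough in the first two subsections, and is fixed afterwards.

\subsection{Fast and slow solutions}

\begin{lemma}\label{twopoint}
If $\tau$ is small enough, the following holds for $r'\in\{r-1,r\}$ and $t_0\in[0,\tau]$. For all $\phi_0\in H^{r'}$ and $z\in H^{r'-1}$, system \eqref{adj} has a unique solution on $[t_0,T]$ with $U(t_0)\in\cH^{r'}$, $\phi(t_0)=\phi_0$ and $\zeta(\tau)=z$. It satisfies
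\begin{equation}\label{tp}
\sup_{[t_0,T]}\|U\|_{\cH^{r'}}+\|\phi\|_{L^2H^{r'+1}}\leq C\big(\|\phi_0\|_{r'}+\|z\|_{r'-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
Given $\zeta\in C([t_0,\tau];H^{r'-1})$, let $\phi$ solve $\partial_t\phi=A\phi+\zeta$ with $\phi(t_0)=\phi_0$, and set
$$\zeta^+(t)=z-\int_t^\tau B\phi\,dt'.$$
By \eqref{gard}, with a constant independent of $\tau\leq 1$,
$$\|\phi\|_{L^2(t_0,\tau;H^{r'+1})}\leq C\big(\|\phi_0\|_{r'}+\sqrt\tau\sup\|\zeta\|_{r'-1}\big).$$
Hence
$$\sup\|\zeta^+\|_{r'-1}\leq\|z\|_{r'-1}+C\|\phi_0\|_{r'}+C\tau\sup\|\zeta\|_{r'-1}.$$
The affine map $\zeta\mapsto\zeta^+$ is therefore a contraction for small $\tau$. Its fixed point gives the solution on $[t_0,\tau]$, which we continue up to $T$ by \eqref{energy}.
\end{proof}

A solution is called \emph{fast} if $\zeta(\tau)=0$. It is called \emph{slow} if it is defined on $[0,T]$ and $\phi(0)=0$. Any solution $U$ on $[t_0,T]$, with $t_0<\tau$ and $U(t_0)\in\cH^r$, splits as
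\begin{equation}\label{split}
U=U^\sharp+U^\flat,
\end{equation}
where $U^\flat=(\phi^\flat,\zeta^\flat)$ is the slow solution with $\zeta^\flat(\tau)=z:=\zeta(\tau)$, and $U^\sharp=(\phi^\sharp,\zeta^\sharp)$ is fast. Lemma \ref{twopoint} gives
\begin{equation}\label{slow}
\sup_{[0,T]}\|U^\flat\|_{\cH^{r'}}+\|\phi^\flat\|_{L^2(0,T;H^{r'+1})}\leq C\|z\|_{r'-1},\qquad r'\in\{r-1,r\},
\end{equation}
and
\begin{equation}\label{fast}
\|U^\sharp(t')\|_{\cH^r}\leq C\|\phi^\sharp(t)\|_r,\qquad t_0\leq t\leq t'\leq\tau .
\end{equation}

\subsection{Dissipation estimate for fast solutions}

We use exponential Fourier weights in the manner of Foias and Temam \cite{FT}. Let $\ell:\Z^d\to\R$ be bounded and $\delta$-Lipschitz, and let $a$ be a coefficient of $A$ or $B$. In the Fourier basis, the entries of $e^{\ell(D)}ae^{-\ell(D)}-a$ are
$$\big(e^{\ell(n)-\ell(n')}-1\big)\hat a(t,n-n').$$
They are bounded by $\delta|n-n'|e^{\delta|n-n'|}|\hat a(t,n-n')|$, and $\hat a$ decays exponentially. For small $\delta$, the inequalities of Peetre and Young thus give
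\begin{equation}\label{conj}
\|e^{\ell(D)}Pe^{-\ell(D)}-P\|_{H^{r+1}\to H^{r-1}}\leq C\delta,\qquad P\in\{A(t),B(t)\},
\end{equation}
where $C$ does not depend on $\ell$, $\delta$ or $t$.

\begin{proposition}\label{propdiss}
If $\delta>0$ and $\tau$ are small enough, there is $C_0$ such that every fast solution on $[t_0,T]$, with $t_0<\tau$ and $U(t_0)\in\cH^r$, satisfies \eqref{dissip} for $t_0\leq t<t'\leq\tau$. Moreover, $e^{\delta|D|}\phi\in L^2(\tau,T;H^{r+1})$.
\end{proposition}

\begin{proof}
The first inequality in \eqref{dissip} follows from \eqref{fast}. For the second one, fix $t_0\leq t_1<t_2\leq\tau$, and set $\eps=t_2-t_1$. For $N\geq1$ and $t\in[t_1,\tau]$, define
$$\ell_t(n)=\delta\,\min\Big(1,\frac{t-t_1}{\eps}\Big)\,\min\big((|n|-\eps^{-1})_+,N\big).$$
This weight is bounded and $\delta$-Lipschitz in $n$. It vanishes at $t=t_1$. Since $\eps^{-1}\leq|n|$ on its support, it satisfies
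$$0\leq\partial_t\ell_t(n)\leq\delta|n|^2.$$

Let $\psi(t)=e^{\ell_t(D)}\phi(t)$. By \eqref{gard} and \eqref{conj},
$$\tfrac12\tfrac{d}{dt}\|\psi\|_r^2\leq-(c-C\delta)\|\psi\|_{r+1}^2+C\|\psi\|_r^2+\|e^{\ell_t(D)}\zeta\|_{r-1}\|\psi\|_{r+1}.$$
We fix $\delta$ such that $C\delta\leq c/2$. The solution being fast, we have $\zeta(t)=-\int_t^\tau B\phi\,dt'$. As the weight is non-decreasing in time, \eqref{conj} yields
$$\|e^{\ell_t(D)}\zeta(t)\|_{r-1}\leq\int_t^\tau\|e^{\ell_{t'}(D)}B(t')\phi(t')\|_{r-1}\,dt'\leq C\sqrt\tau\,\|\psi\|_{L^2(t_1,\tau;H^{r+1})}.$$
It follows from Gronwall's lemma that
$$\sup_{[t_1,\tau]}\|\psi\|_r^2+\|\psi\|_{L^2(t_1,\tau;H^{r+1})}^2\leq C\|\phi(t_1)\|_r^2+C\tau^2\|\psi\|_{L^2(t_1,\tau;H^{r+1})}^2,$$
with $C$ independent of $\tau$, $\eps$ and $N$. The last term is finite, and is absorbed when $\tau$ is small. As $N\to+\infty$, the weight $\ell_{t_2}(n)$ increases to
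$$\delta(|n|-\eps^{-1})_+\geq\delta|n|-\delta/\eps,$$
which proves \eqref{dissip}.

In particular, $e^{\delta|D|}U(\tau)\in\cH^r$, since $\zeta(\tau)=0$. Conjugate \eqref{adj} on $[\tau,T]$ by $e^{\delta\min(|D|,N)}$. By \eqref{conj}, the energy estimate \eqref{energy} holds for the conjugated system uniformly in $N$. This gives the last assertion.
\end{proof}

For a solution on $[t_0,T]$, set
$$\mathcal I(t_0)=\|\chi\phi\|_{L^2(t_0,T;H^{r+1})}.$$
We apply Theorem \ref{LRthm} to $\phi^\sharp=\phi-\phi^\flat$, with $\kappa$ supported in $V_0$. Note that $\kappa\phi=\kappa\chi\phi$ for $t\leq\tau$, and that $\|\phi^\flat\|_{L^2H^r}\leq C\|z\|_{r-2}$ by \eqref{slow}. Together with \eqref{fast}, this gives
\begin{equation}\label{fastobs}
\|U^\sharp(t_1)\|_{\cH^r}\leq\exp\Big(\frac{C}{t_1-t_0}\Big)\big(\mathcal I(t_0)+\|z\|_{r-2}\big),\qquad 0\leq t_0<t_1\leq\tau .
\end{equation}

\subsection{Sweeping estimate}

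Fix a smooth function $\chi_1$, equal to $1$ on the boxes $I_i\times V_i$ for $1\leq i\leq k$, and compactly supported in the interior of $\{\chi=1\}\cap\{\tau<t<T\}$.

\begin{lemma}\label{sweep}
Let $t_0\in[0,\tau]$. Every solution of \eqref{adj} on $[t_0,T]$, with $U(t_0)\in\cH^r$ and $F,G\in L^2H^{r-1}$, satisfies $\|\zeta(t_0)\|_{r-1}\leq C\mathcal M$, where
$$\mathcal M=\|\chi_1\phi\|_{L^2H^{r+1}}+\|(F,G)\|_{L^2H^{r-1}}+\|U(t_0)\|_{\cH^{r-1}}.$$
\end{lemma}

\begin{proof}
The energy estimate \eqref{energy} at the level $r-1$ gives
\begin{equation}\label{weak}
\sup_{[t_0,T]}\|\phi\|_{r-1}+\|\phi\|_{L^2H^r}\leq C\mathcal M .
\end{equation}
Let $(\kappa_i)$ be a smooth partition of unity subordinate to $V_1,\dots,V_k$. The pair $(\phi_i,\zeta_i)=\kappa_iU$ solves \eqref{adj} with the source terms
$$F_i=\kappa_iF+[\kappa_i,A]\phi,\qquad G_i=\kappa_iG+[\kappa_i,B]\phi.$$
The commutators are of order one, so that $\|(F_i,G_i)\|_{L^2H^{r-1}}\leq C\mathcal M$.

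By \eqref{gard} and the Lax--Milgram lemma, $A(t)-\Lambda$ is an isomorphism from $H^{r+1}$ onto $H^{r-1}$ when $\Lambda$ is large. Hence $K=B(A-\Lambda)^{-1}$ is a $C^1$ family of bounded operators on $H^{r-1}$, and $KA=B+\Lambda K$ on $H^{r+1}$. The function $\eta_i=\zeta_i-K\phi_i$ then solves
$$\partial_t\eta_i=-K\eta_i+R_i,\qquad R_i=G_i-KF_i-(\partial_tK+\Lambda K+K^2)\phi_i,$$
with $\|R_i\|_{L^2H^{r-1}}\leq C\mathcal M$. This is an ordinary differential equation in $H^{r-1}$, which can be integrated in both time directions. For any $t_i\in I_i$, we thus have
\begin{equation}\label{ode}
S_i:=\sup_{[t_0,T]}\|\eta_i\|_{r-1}\leq C\big(\|\eta_i(t_i)\|_{r-1}+\mathcal M\big).
\end{equation}

Let $\vartheta\in C_0^\infty(I_i)$ be non-negative, of integral $1$, and supported within distance $\eps$ of $t_i$. The first equation in \eqref{adj} gives
$$\int\vartheta\zeta_i\,dt=-\int\big(\vartheta'\phi_i+\vartheta A\phi_i+\vartheta F_i\big)\,dt.$$
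Since $\phi_i=\kappa_i\chi_1\phi$ on $I_i$, this identity and \eqref{weak} imply $\|\int\vartheta\eta_i\,dt\|_{r-1}\leq C_\eps\mathcal M$. On the other hand, the equation for $\eta_i$ shows that
$$\Big\|\eta_i(t_i)-\int\vartheta\eta_i\,dt\Big\|_{r-1}\leq C\eps S_i+C\mathcal M .$$
For $\eps$ small, \eqref{ode} then gives $S_i\leq C\mathcal M$. We conclude by writing $\zeta=\sum_i\eta_i+K\phi$ and using \eqref{weak}.
\end{proof}

\subsection{Unique continuation}

\begin{lemma}\label{UC}
Let $U$ be a solution on $[t_0,T]$, with $t_0<\tau$ and $U(t_0)\in\cH^r$. If $\chi\phi=0$, then $\zeta(\tau)=0$.
\end{lemma}

\begin{proof}
We first prove that the slow part $U^\flat$ is analytic in $y$. We do so by using translations as parameters, a device borrowed from \cite{Ang}. Let $\mathcal X$ be the Hilbert space of the pairs $W=(\psi,\eta)$ such that
$$\psi\in L^2(0,T;H^{r+1})\cap H^1(0,T;H^{r-1}),\quad\psi(0)=0,\quad\eta\in H^1(0,T;H^{r-1}).$$
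For small $\sigma\in\mathbb C^d$, let $A_\sigma$ and $B_\sigma$ be the operators whose coefficients are evaluated at $y+\sigma$. Define
$$\mathcal P_\sigma W=\big(\partial_t\psi-A_\sigma\psi-\eta,\ \ \partial_t\eta-B_\sigma\psi,\ \ \chi_1\psi,\ \ \pi_N\eta(0)\big).$$
This is a holomorphic family of bounded operators from $\mathcal X$ to the Hilbert space
$$L^2H^{r-1}\times L^2H^{r-1}\times L^2H^{r+1}\times H^{r-1}.$$
We have $\|\eta(0)\|_{r-2}\leq\|\pi_N\eta(0)\|_{r-1}+N^{-1}\|\eta(0)\|_{r-1}$. For $N$ large, Lemma \ref{sweep} with $t_0=0$ thus gives $\|\eta(0)\|_{r-1}\leq C\|\mathcal P_0W\|$. By \eqref{energy} and the equations, it follows that $\|W\|_{\mathcal X}\leq C\|\mathcal P_0W\|$. Hence $\mathcal P_0$ has a bounded left inverse $\mathcal L$, and $(\mathcal L\mathcal P_\sigma)^{-1}$ exists and is holomorphic near $\sigma=0$.

For real $\sigma$, write $v_\sigma(t,y)=v(t,y+\sigma)$. If $\sigma$ is small, then $\phi_\sigma=0$ near the support of $\chi_1$, that is, $\chi_1\phi^\flat_\sigma=-\chi_1\phi^\sharp_\sigma$. Therefore
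$$U^\flat_\sigma=(\mathcal L\mathcal P_\sigma)^{-1}\mathcal L\big(0,\ 0,\ -\chi_1\phi^\sharp_\sigma,\ \pi_N\zeta^\flat_\sigma(0)\big).$$
The right-hand side extends holomorphically to a complex neighborhood of $\sigma=0$. Indeed, $\pi_N\zeta^\flat(0)$ is a trigonometric polynomial, and $e^{\delta|D|}\phi^\sharp\in L^2(\tau,T;H^{r+1})$ by Proposition \ref{propdiss}.

Fix $t\in(t_0,\tau)$. By the identity theorem, the $n$-th Fourier coefficient of this extension at time $t$ is $e^{in\cdot\sigma}\widehat{U^\flat}(t,n)$. The extension is bounded in $\cH^r$ for $|\sigma|\leq\eps$, with some $\eps>0$. Taking $\sigma=-i\eps n/|n|$, we see that $\widehat{U^\flat}(t,n)$ decays exponentially. Thus $\phi^\flat(t)$ is real-analytic. So is $\phi^\sharp(t)$, by \eqref{dissip}. Their sum $\phi(t)$ vanishes on $V_0$, hence on $\T^d$.

It follows that $\zeta=\partial_t\phi-A\phi=0$ on $(t_0,\tau)$, and $\zeta(\tau)=0$ by continuity.
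\end{proof}

\subsection{Proof of Theorem \ref{obs}}

Let $U$ be a solution on $[\tau/2,T]$, and let $z=\zeta(\tau)$. By \eqref{slow}, and by \eqref{fastobs} on the interval $[\tau/2,\tau]$,
$$\|U(\tau)\|_{\cH^{r-1}}\leq C\big(\mathcal I(\tau/2)+\|z\|_{r-2}\big).$$
Lemma \ref{sweep} with $t_0=\tau$ then yields
\begin{equation}\label{relaxed}
\|z\|_{r-1}\leq C\big(\mathcal I(\tau/2)+\|z\|_{r-2}\big).
\end{equation}
We claim that the last term can be removed:
\begin{equation}\label{zobs}
\|z\|_{r-1}\leq C\,\mathcal I(\tau/2).
\end{equation}
If not, there are solutions $U_j$ with $\|z_j\|_{r-1}=1$ and $\mathcal I_j(\tau/2)\to0$. Along a subsequence, $z_j$ converges to some $z$, weakly in $H^{r-1}$ and strongly in $H^{r-2}$. By \eqref{relaxed}, we have $z\neq0$. By \eqref{slow} and \eqref{fastobs}, the sequence $U_j(3\tau/4)$ is bounded in $\cH^r$, so we may assume that it converges weakly. The solution on $[3\tau/4,T]$ starting from this limit satisfies $\chi\phi=0$ and $\zeta(\tau)=z\neq0$. This contradicts Lemma \ref{UC}.

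Now let $0\leq t_0<t_1\leq\tau/2$. Estimate \eqref{zobs} gives $\|z\|_{r-1}\leq C\mathcal I(t_0)$. The theorem follows from \eqref{split}, \eqref{slow} and \eqref{fastobs}. \qed

\subsection{Proof of Theorem \ref{lin}}

Theorem \ref{lin} follows from the case $g=0$ of the next statement, after extending the control by zero.

\begin{proposition}\label{control}
Let $s$ and $Q$ be as in Theorem \ref{lin}. There are $T'\in(0,T)$, $\chi_0\in C_0^\infty(Q)$ and $\tau,C>0$ with the following property. Let $0\leq t_0<t_1\leq\tau/2$, let $(\xi_0,\xi_1)\in H^{s+1}\times H^s$, and let $g\in L^2(0,T';H^{s-1})$ vanish for $t>T'-t_1$. Then there is a function $h$, depending linearly on $(\xi_0,\xi_1,g)$ and vanishing for $t>T'-t_0$, such that the solution of \eqref{KV} with source term $g+\chi_0h$ satisfies $\xi=\partial_t\xi=0$ on $[T'-t_0,T']$ and
$$\|h\|_{L^2H^{s-1}}+\|\xi\|_{E([0,T'])}\leq e^{\frac{C}{t_1-t_0}}\big(\|\xi_0\|_{s+1}+\|\xi_1\|_s+\|g\|_{L^2H^{s-1}}\big).$$
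\end{proposition}

\begin{proof}
By compactness, there are finitely many boxes $I_i'\times V_i$, with closures in $Q$, such that the balls $V_i$ cover $\T^d$. Let $t^*$ be the largest right endpoint of the intervals $I_i'$, and let $V_0$ be the corresponding ball. Choose $\tau_*>0$ such that $[t^*,t^*+2\tau_*]\times\overline{V_0}\subset Q$, and set $T'=t^*+2\tau_*$. Take $\chi_0\in C_0^\infty(Q)$ equal to $1$ near all these closed boxes. Then $\chi(t,y)=\chi_0(T'-t,y)$ is a sweeping cutoff on $[0,T']$.

Let $A(t)=\mathcal A(T'-t)^*$, $B(t)=\mathcal B(T'-t)^*$ and $r=-s$. For a solution $U$ of \eqref{adj} on $[t_0,T']$, set $(\tilde\phi,\tilde\zeta)(t)=U(T'-t)$. With $\langle\cdot,\cdot\rangle$ the duality extending the $L^2$ product, the equations give
\begin{equation}\label{dual}
\Big[\langle\partial_t\xi,\tilde\phi\rangle+\langle\xi,\tilde\zeta\rangle\Big]_{0}^{T'-t_0}=\int_0^{T'-t_0}\langle g+\chi_0h,\tilde\phi\rangle\,dt.
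\end{equation}
The quantity
$$L(U)=\langle\xi_1,\tilde\phi(0)\rangle+\langle\xi_0,\tilde\zeta(0)\rangle+\int_0^{T'-t_1}\langle g,\tilde\phi\rangle\,dt$$
only involves the restriction of $U$ to $[t_1,T']$. By \eqref{energy} and Theorem \ref{obs},
$$|L(U)|\leq e^{\frac{C}{t_1-t_0}}\big(\|\xi_0\|_{s+1}+\|\xi_1\|_s+\|g\|_{L^2H^{s-1}}\big)\|\chi_0\tilde\phi\|_{L^2H^{1-s}}.$$
Hence $\chi_0\tilde\phi\mapsto-L(U)$ is a well-defined bounded functional on a subspace of $L^2(0,T'-t_0;H^{1-s})$. We extend it by continuity, and then by zero on the orthogonal complement. The extension is represented by some $h\in L^2(0,T'-t_0;H^{s-1})$, which depends linearly on the data and is real for real data.

As $U(t_0)\in\cH^{-s}$ is arbitrary, \eqref{dual} shows that $\xi=\partial_t\xi=0$ at time $T'-t_0$. They remain zero afterwards. The bound on $\xi$ follows from \eqref{energy2}.
\end{proof}

\section{Proof of local exact controllability of the compressible Navier--Stokes equations}\label{secNS}

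The integer $s>d/2$ is again that of Definition \ref{def}. We use two standard facts. First, $H^s$ is an algebra on which smooth functions act smoothly by left composition. Second, consider a set of diffeomorphisms $X$ of $\T^d$ such that $X-\id$ is bounded in $H^{s+1}$ and $\det\nabla X$ is bounded below by a positive constant. Then their inverses form a set of the same kind, and the maps $v\mapsto v\circ X$ are uniformly bounded on $H^k$ for $0\leq k\leq s+1$. Composition and inversion are continuous in these topologies. See \cite{IKT}.

\subsection{Lagrangian formulation}

For $d\times d$ matrices $M$ and $M'$ with $\det M>0$, set
$$\Sigma(y,M,M')=\Big(\mu M'M^{-1}+\Big[(\lambda+\mu)\operatorname{Tr}(M'M^{-1})-p\Big(\frac{\bar\rho_0(y)}{\det M}\Big)\Big]I\Big)(\det M)M^{-T}.$$
Let $X(t,\cdot)$ be a family of diffeomorphisms, and define
\begin{equation}\label{euler}
\rho=\frac{\bar\rho_0}{\det\nabla X}\circ X^{-1},\qquad u=(\partial_tX)\circ X^{-1}.
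\end{equation}
The continuity equation then holds automatically. By the Piola identity, the momentum equation is equivalent to
\begin{equation}\label{lag}
\partial_t^2X=\bar\rho_0^{-1}\dv\Sigma(y,\nabla X,\nabla\partial_tX)+b(t,X)+(f/\rho)\circ X,
\end{equation}
where the divergence is taken row by row. The flow $\bar X$ solves \eqref{lag} with $f=0$, and it corresponds to $(\bar\rho,\bar u)$ through \eqref{euler}.

Write $X=\bar X+\xi$. Since $\Sigma$ is affine in $M'$, the first two terms on the right-hand side of \eqref{lag} take the form
$$\mathcal N_0(t,\xi)+\mathcal N_1(t,\xi)\partial_t\xi.$$
Here $\mathcal N_0(t,\cdot)$ and $\mathcal N_1(t,\cdot)$ are $C^2$ maps from a small ball of $H^{s+1}$ into $H^{s-1}$ and $\mathcal L(H^{s+1},H^{s-1})$ respectively, with derivatives bounded uniformly in $t$. Set $\mathcal A(t)=\mathcal N_1(t,0)$ and $\mathcal B(t)=D_\xi\mathcal N_0(t,0)$. Equation \eqref{lag} becomes
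\begin{equation}\label{nonlin}
\partial_t^2\xi=\mathcal A\partial_t\xi+\mathcal B\xi+\mathcal R(\xi)+(f/\rho)\circ X,
\end{equation}
where
$$\mathcal R(\xi)=\mathcal N_0(t,\xi)-\mathcal N_0(t,0)-\mathcal B\xi+\big(\mathcal N_1(t,\xi)-\mathcal N_1(t,0)\big)\partial_t\xi.$$
We have $\mathcal R(0)=0$. On every interval $I\subset[0,T]$, Taylor's formula gives, for small $\xi$ and $\xi'$,
\begin{equation}\label{quad}
\|\mathcal R(\xi)-\mathcal R(\xi')\|_{L^2(I;H^{s-1})}\leq C\big(\|\xi\|_{E(I)}+\|\xi'\|_{E(I)}\big)\|\xi-\xi'\|_{E(I)},
\end{equation}
with $C$ independent of $I$.

The differential operators $\mathcal A$ and $\mathcal B$ satisfy the assumptions of Section \ref{facts}. Indeed, $\bar X-\id$ is analytic in space, as one sees by solving $\partial_t\bar X=\bar u(t,\bar X)$ for complex initial points close to $\T^d$. The pressure enters the coefficients only through $p(\bar\rho(t,\bar X))$, $p'(\bar\rho(t,\bar X))$ and their spatial derivatives, which are analytic in space under either assumption on $p$. Finally, with $n'=(\nabla\bar X)^{-T}n$, the left-hand side of \eqref{LH} equals
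$$\frac{\det\nabla\bar X}{\bar\rho_0}\big(\mu|n'|^2|v|^2+(\lambda+\mu)(n'\cdot v)^2\big)\geq\frac{\det\nabla\bar X}{\bar\rho_0}\min(\mu,\nu)|n'|^2|v|^2.$$

By \eqref{flush}, the open set
$$Q=\{(t,y):(t,\bar X(t,y))\in\cO\}$$
projects onto $\T^d$. We take $T'$, $\chi_0$ and $\tau$ from Proposition \ref{control}.

\subsection{Null-controllability of the nonlinear Lagrangian equation}

We adapt the source term method of Liu, Takahashi and Tucsnak \cite{LTT}. The difference is that the control compensating a given source term starts acting at time $0$, before this source term appears.

\begin{proposition}\label{nonlinprop}
If $e_1=\|\xi_0\|_{s+1}+\|\xi_1\|_s$ is small enough, there are $h$ and $\xi$ on $[0,T]$ such that
$$\partial_t^2\xi=\mathcal A\partial_t\xi+\mathcal B\xi+\mathcal R(\xi)+\chi_0h,\qquad(\xi,\partial_t\xi)(0)=(\xi_0,\xi_1),$$
with $\xi=\partial_t\xi=0$ on $[T',T]$ and
$$\|\xi\|_{E([0,T])}+\|h\|_{L^2H^{s-1}}\leq Ce_1.$$
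\end{proposition}

\begin{proof}
For $j\geq1$, let $t_j=\tau/(2j)$ and $J_j=[T'-t_j,T'-t_{j+1}]$. Let also $J_0=[0,T'-t_1]$. We introduce the norms
$$\|g\|_{\mathcal G}=\sup_{j\geq0}e^{3j^3}\|g\|_{L^2(J_j;H^{s-1})},\qquad\|\xi\|_{\mathcal E}=\sup_{j\geq0}e^{2j^3}\|\xi\|_{E(J_j)},$$
and denote by $\mathcal G$ the Banach space defined by the first one.

Let $g\in\mathcal G$. For each $j\geq0$, apply Proposition \ref{control} with the pair of times $t_{j+2}<t_{j+1}$ and the source term $g\mathbf 1_{J_j}$. The initial data are $(\xi_0,\xi_1)$ if $j=0$, and zero otherwise. We obtain pairs $(\xi^j,h^j)$ such that $\xi^j=0$ on $J_i$ for all $i\geq j+2$, and
$$\|\xi^j\|_{E([0,T'])}+\|h^j\|_{L^2H^{s-1}}\leq e^{C(j+2)^2-3j^3}\big(e_1+\|g\|_{\mathcal G}\big).$$
The series $\xi=\sum_j\xi^j$ and $h=\sum_jh^j$ converge, and they depend linearly on $(\xi_0,\xi_1,g)$. They solve \eqref{KV} with source term $g+\chi_0h$, and $\xi(T')=\partial_t\xi(T')=0$. Only the indices $j\geq i-1$ contribute on $J_i$, and
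$$\sum_{j\geq\max(0,i-1)}e^{C(j+2)^2-3j^3}\leq C'e^{-2i^3}.$$
Therefore
\begin{equation}\label{linbound}
\|\xi\|_{\mathcal E}+\|\xi\|_{E([0,T'])}+\|h\|_{L^2H^{s-1}}\leq C\big(e_1+\|g\|_{\mathcal G}\big).
\end{equation}

Since $e^{-4j^3}\leq e^{-3j^3}$, estimate \eqref{quad} on the intervals $J_j$ gives
$$\|\mathcal R(\xi)-\mathcal R(\xi')\|_{\mathcal G}\leq C\big(\|\xi\|_{\mathcal E}+\|\xi'\|_{\mathcal E}\big)\|\xi-\xi'\|_{\mathcal E}.$$
By \eqref{linbound} and linearity, the map $g\mapsto\mathcal R(\xi)$ is thus a contraction of the ball $\{\|g\|_{\mathcal G}\leq e_1\}$ into itself when $e_1$ is small. Its fixed point provides $\xi$ and $h$ on $[0,T']$. We extend them by zero to $[T',T]$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first choose the labels of the particles by solving a Jacobian equation, as in \cite{DM}. The map
$$\Psi(\beta)=\big(\bar\rho_0\circ(\id+\beta)\big)\det(I+\nabla\beta)$$
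is smooth from a small ball of $H^{s+1}$ into the affine space of the $H^s$ functions which have the same integral as $\bar\rho_0$. Its differential at $0$ is $\beta\mapsto\dv(\bar\rho_0\beta)$. On functions with zero mean, this differential has the bounded right inverse $\bar\rho_0^{-1}\nabla\Delta^{-1}$. By the implicit function theorem, for small $e_0$ there is $\beta$ with
$$\Psi(\beta)=\rho_0,\qquad\|\beta\|_{s+1}\leq Ce_0.$$
For the second assertion of the theorem, we use the given $\beta$ instead. It also satisfies $\Psi(\beta)=\rho_0$, because $\bar X(T)$ sends $\bar\rho_0\,dx$ to $\bar\rho(T)\,dx$.

Let $X_0=(\id+\beta)^{-1}$, and set
\begin{align*}
\xi_0&=X_0-\id=-\beta\circ X_0,\\
\xi_1&=u_0\circ X_0-\bar u_0=(u_0-\bar u_0)\circ X_0+(\bar u_0\circ X_0-\bar u_0).
\end{align*}
Then $e_1\leq C(e_0+\|\beta\|_{s+1})$, and Proposition \ref{nonlinprop} provides $\xi$ and $h$. Since $H^{s+1}\subset C^1$, the maps $X(t)=\bar X(t)+\xi(t)$ are diffeomorphisms when $e_1$ is small. Define $(\rho,u)$ by \eqref{euler}, and set
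$$f=\rho\,\big((\chi_0h)\circ X^{-1}\big).$$
Then \eqref{nonlin} holds, so that $(\rho,u)$ solves \eqref{NS}.

At time $0$, we have $\rho(0)=\Psi(\beta)=\rho_0$ and $u(0)=u_0$. For $t\geq T'$, we have $X=\bar X$, hence $(\rho,u)=(\bar\rho,\bar u)$. The image of the support of $\chi_0$ under $(t,y)\mapsto(t,\bar X(t,y))$ is a compact subset of $\cO$. As $\xi$ is uniformly small, $f$ is compactly supported in $\cO$.

The required regularity and estimate \eqref{cost} follow from the identities
\begin{align*}
(u-\bar u)\circ X&=\partial_t\xi+\bar u(t,\bar X)-\bar u(t,\bar X+\xi),\\
(\rho-\bar\rho)\circ X&=\frac{\bar\rho_0}{\det\nabla(\bar X+\xi)}-\bar\rho(t,\bar X+\xi).
\end{align*}
Apart from $\partial_t\xi$, their right-hand sides are smooth functions of $(t,y,\xi)$ and of $(t,y,\xi,\nabla\xi)$ respectively, which vanish when $\xi\equiv0$.

Finally, the flow of $u$ is $X(t)\circ X_0^{-1}$. At time $T$, it equals $\bar X(T)\circ(\id+\beta)=\Phi$. \qed

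\section{Proof of the necessity of the flushing condition}\label{secnec}

This section proves Proposition \ref{nec}, by means of the effective viscous flux identity of \cite{Hoff,Lions}. Let $X$ be the flow of $u$, with $X(0)=\id$. Since $u\in L^1(0,T;H^{s+1})$ and $s+1>d/2+1$, it is a continuous curve of $H^{s+1}$ diffeomorphisms \cite{BV}. Gronwall's lemma gives
$$|X-\bar X|\leq C\|u-\bar u\|_{L^1(0,T;L^\infty)}.$$
If $\eps$ and $V$ are small, the set $X(t,\overline V)$ thus stays at a fixed positive distance from the support of $f(t)$.

Let $\mathcal K=\Delta^{-1}\dv$ and $R_{ij}=\Delta^{-1}\partial_i\partial_j$, and set $\Gamma=\mathcal K(\rho u)\in C([0,T];H^{s+1})$. Apply $\mathcal K$ to the momentum equation written in conservative form, and use $(\partial_t+u\cdot\nabla)\log\rho=-\dv u$. This gives
\begin{equation}\label{flux}
(\partial_t+u\cdot\nabla)(\nu\log\rho+\Gamma)+p(\rho)=\langle p(\rho)\rangle+\mathcal K(\rho b)+\mathcal Kf+\sum_{i,j}[u_j,R_{ij}](\rho u_i),
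\end{equation}
where $\langle\cdot\rangle$ denotes the mean value on $\T^d$.

The symbols satisfy $|R_{ij}(n)-R_{ij}(n')|\leq C|n-n'|/(1+|n|)$ on $\Z^d$. Since $H^s$ is an algebra, it follows that
$$\|[v,R_{ij}]w\|_{s+1}\leq C\|v\|_{s+1}\|w\|_s.$$
Moreover, $\mathcal Kf(t)$ is harmonic outside the support of $f(t)$, so that all its derivatives are bounded by multiples of $\|f(t)\|_0$ near $X(t,\overline V)$. The right-hand side of \eqref{flux}, composed with $X$, is therefore a function $q\in L^2(0,T;H^{s+1}(V))$.

Set $\gamma=\Gamma\circ X$ and $\Theta=\nu\log(\rho\circ X)+\gamma$. On $[0,T]\times V$, we have
$$\partial_t\Theta=-p\big(e^{(\Theta-\gamma)/\nu}\big)+q.$$
Here $\gamma\in C([0,T];H^{s+1}(V))$, and $\Theta(T)\in H^{s+1}(V)$ because $\rho(T)$ is smooth. We solve this ordinary differential equation backward in $H^{s+1}(V)$. By uniqueness, its solution coincides with $\Theta$, which is bounded. Moser's estimate
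$$\|p(e^{v})\|_{H^{s+1}(V)}\leq C(\|v\|_{L^\infty})\big(1+\|v\|_{H^{s+1}(V)}\big)$$
then excludes blow-up. Hence $\Theta(0)\in H^{s+1}(V)$, and $\rho(0)\in H^{s+1}(V)$.

There are densities arbitrarily close to $\bar\rho_0$ in $H^s$, with the same mass, which do not belong to $H^{s+1}(V)$. In view of \eqref{cost}, local exact controllability fails. \qed

\section{Application: control of a uniform flow from a small ball}\label{secapp}

Let $b=0$, and let $\bar\rho>0$ and $\bar u\in\R^d$ be constant. The pressure law is any smooth function. For $S\subset\T^d$, define
$$T_*(S)=\sup_{y\in\T^d}\inf\{t>0:y+t\bar u\in S\}\in[0,+\infty].$$

\begin{corollary}
Let $\omega$ be a non-empty open subset of $\T^d$. System \eqref{NS} is locally exactly controllable to $(\bar\rho,\bar u)$ from $(0,T)\times\omega$ if $T>T_*(\omega)$, and it is not if $T<T_*(\overline\omega)$. When the components of $\bar u$ are rationally independent, $T_*(\omega)$ is finite for every such $\omega$.
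\end{corollary}

\begin{proof}
If $T>T_*(\omega)$, then \eqref{flush} holds and Theorem \ref{main} applies. If $T<T_*(\overline\omega)$, there is a closed segment $y_0+[0,T]\bar u$ which avoids $\overline\omega$, and Proposition \ref{nec} applies. In the rationally independent case, Kronecker's theorem shows that the open sets $\omega-t\bar u$, $t>0$, cover $\T^d$. By compactness, finitely many of them suffice.
\end{proof}

Theorem \ref{main} also applies to a fluid at rest, $\bar u=0$. It gives local exact controllability in any time $T>0$ from an arbitrarily small ball which moves continuously and visits every point of the torus during $(0,T)$.

\section{Appendix: proof of Theorem \ref{LRthm}}

We use the following result of Vessella \cite{Ves}; see also \cite{AE} and \cite[Lemma 1]{EMZ}. Let $S$ be a subset of positive measure of a ball $B_R\subset\R^d$, and let $\varrho>0$. There are $C>0$ and $\theta_0\in(0,1)$ such that every function $v$ satisfying $|\partial^\alpha v|\leq M\varrho^{-|\alpha|}|\alpha|!$ on $B_R$, for all $\alpha$, obeys
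$$\|v\|_{L^\infty(B_R)}\leq CM^{1-\theta_0}\|v\|_{L^1(S)}^{\theta_0}.$$

\medskip
\noindent\emph{Step 1: an interpolation inequality.} Let $v$ be a function on $\T^d$ with $M=\|e^{\delta|D|}v\|_r<+\infty$. Its Fourier expansion gives $|\partial^\alpha v|\leq CM\varrho^{-|\alpha|}|\alpha|!$, with $\varrho$ depending only on $\delta$. We apply the above result on a ball containing a period cell, with $S$ a ball on which $\kappa=1$. We obtain
$$\|v\|_0\leq CM^{1-\theta_0}\|\kappa v\|_0^{\theta_0}.$$
With $k=|r|$, Sobolev interpolation gives
$$\|v\|_r\leq\|v\|_0^{1/2}\|v\|_{2k}^{1/2},\qquad\|\kappa v\|_0\leq\|\kappa v\|_r^{1/2}\|\kappa v\|_k^{1/2}.$$
Both $\|v\|_{2k}$ and $\|\kappa v\|_k$ are at most $CM$. Hence, with $\theta=\theta_0/4$,
\begin{equation}\label{interp}
\|v\|_r\leq C\|\kappa v\|_r^\theta\,\|e^{\delta|D|}v\|_r^{1-\theta}.
\end{equation}

Set $\mathcal I=\|\kappa\phi\|_{L^2(t_0,t_1;H^r)}$, and let $t_0\leq t<t+\eps\leq t_1$. There is $t'\in(t+\eps/2,t+\eps)$ such that $\|\kappa\phi(t')\|_r\leq(2/\eps)^{1/2}\mathcal I$. Applying \eqref{interp} to $\phi(t')$, and using \eqref{dissip} and $\eps\leq1$, we get
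\begin{equation}\label{step}
\|\phi(t+\eps)\|_r\leq C_0\|\phi(t')\|_r\leq e^{C_1/\eps}\,\mathcal I^\theta\,\|\phi(t)\|_r^{1-\theta}.
\end{equation}

\medskip
\noindent\emph{Step 2: iteration.} This is a multiplicative form of the telescoping argument of Miller \cite{Mil}, which is also used in \cite{BPS}. If $\mathcal I=0$, the conclusion follows from \eqref{step}. Otherwise, set
$$q=1-\theta/2,\qquad T_j=t_0+q^j(t_1-t_0),\qquad\eps_j=T_j-T_{j+1}=(1-q)q^j(t_1-t_0).$$
Applying \eqref{step} on the successive intervals $[T_{j+1},T_j]$ gives, for every $J\geq1$,
$$\|\phi(t_1)\|_r\leq\exp\Big(C_1\sum_{j<J}\frac{(1-\theta)^j}{\eps_j}\Big)\,\mathcal I^{1-(1-\theta)^J}\,\|\phi(T_J)\|_r^{(1-\theta)^J}.$$
Since $1-\theta<q$, the sum is at most $C/(t_1-t_0)$. The sequence $\|\phi(T_J)\|_r$ is bounded, and letting $J\to+\infty$ proves Theorem \ref{LRthm}. \qed

\end{document}
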